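\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\def\Alt{\operatorname{Alt}}
\def\Sym{\operatorname{Sym}}
\def\pr{\operatorname{pr}}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\eps{\varepsilon}

\begin{document}

\title{Automatic continuity of infinite products of finite simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be the Cartesian product of a sequence of finite simple groups, with its profinite topology. We determine when $G$ has the automatic continuity property, that is, when every homomorphism from $G$ to a separable topological group is continuous. This was previously understood only for special targets, such as the infinite symmetric group. We show that the property holds if and only if the minimal degrees of faithful linear representations of the factors tend to infinity. In particular it holds for $\prod_{n\geq 5}\Alt(n)$, which answers the question of whether a non-discrete locally compact group can have automatic continuity. The proof combines commutator theorems for finite groups with a repeated halving argument.
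\end{abstract}

\section{Introduction}

Let $G$ be a topological group. One says that $G$ has the \emph{automatic continuity property} if every abstract homomorphism from $G$ to a separable topological group is continuous. Many large Polish groups have this property. Examples are the infinite symmetric group \cite{KR}, the homeomorphism groups of the Cantor set \cite{RS} and of compact manifolds \cite{Ma}, the automorphism group of a standard probability space \cite{BBM}, and the unitary group of $\ell^2$ \cite{Ts}. See \cite{Ro} for a survey.

Locally compact groups behave differently. The circle, the $p$-adic integers and all infinite powers of a non-trivial finite group admit discontinuous homomorphisms to separable groups. Moreover, the method of ample generics from \cite{KR} never applies to a non-trivial locally compact Polish group \cite{We}. The question of whether \emph{any} non-discrete locally compact Polish group has automatic continuity is recorded by Le Ma\^{\i}tre and Wesolek \cite{LW}. Thomas and Zapletal \cite{TZ} consider the problem of deciding which infinite products of finite groups have it. As far as we know, no example has been found in either setting.

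In this paper we answer the first question affirmatively, and solve the second problem for products of simple groups. For a finite group $S$, let $\deg(S)$ be the least $d$ such that $S$ embeds in $GL_d(K)$ for some finite field $K$.

\begin{theorem}\label{main}
Let $S_1,S_2,\ldots$ be finite simple groups and let $G=\prod_n S_n$. The following are equivalent:
\begin{enumerate}
\item[(a)] $G$ has the automatic continuity property;
\item[(b)] $\deg(S_n)\to\infty$ as $n\to\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
By the classification of finite simple groups, (b) says that almost all $S_n$ are alternating or classical, and that their degrees or Lie ranks tend to infinity. The underlying fields may vary arbitrarily. The classification is not needed for products of alternating groups.
\end{remark}

\begin{corollary}\label{examples}
The following hold:
\begin{enumerate}
\item[(a)] The infinite compact metrizable group $\prod_{n\geq5}\Alt(n)$ has the automatic continuity property.
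\item[(b)] There is a non-discrete, second countable, topologically simple, locally compact group with the automatic continuity property.
\item[(c)] If $\deg(S_n)\to\infty$, then every homomorphism from $\prod S_n/\bigoplus S_n$ to a separable Hausdorff group is trivial. The same is therefore true for the non-principal ultraproducts of the $S_n$ and their quotients.
\end{enumerate}
\end{corollary}

The closest earlier result is due to Thomas \cite{Th}, who built on work of Saxl, Shelah and Thomas \cite{SST}. He showed that, for non-abelian $S_n$, condition (b) holds exactly when all subgroups of countable index in $G$ are open. Equivalently, all homomorphisms $G\to\Sym(\N)$ are continuous. The implication (a)$\Rightarrow$(b) of Theorem~\ref{main} is thus essentially known, and the new content is the converse. For certain profinite branch groups, Le Ma\^{\i}tre and Wesolek \cite{LW} proved continuity of homomorphisms to Polish groups which are non-archimedean, locally compact, or have a compatible bi-invariant metric. These results do not cover general targets such as the unitary group of $\ell^2$.

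Our method also applies to factors which are far from simple.

\begin{theorem}\label{main2}
Fix $d\in\N$. For each $n$, let $G_n$ be a finite group generated by simple subgroups $S_{n,1},\ldots,S_{n,d}$. Assume that $\deg(S_{n,i})\to\infty$ as $n\to\infty$ for every $i$. Then $\prod_nG_n$ has the automatic continuity property.
\end{theorem}

\begin{remark}
Our examples of topologically simple groups are not compactly generated, and none of our examples is a pro-$p$ group. We do not know whether examples of these two kinds exist.
\end{remark}

The plan of the proof comes from the work of Carbone, Ershov and Ritter on complete Kac-Moody groups \cite[Section~4]{CER}. They need to show that an abstract normal subgroup $\Lambda$ of a compact group $K$ is all of $K$. To do so, they find finitely many elements $a_i\in\Lambda$ for which the products $[a_1,g_1]\cdots[a_d,g_d]$ exhaust $[K,K]$. We use this idea twice.

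First, we attach to a product $G$ of finite groups a dense normal subgroup $\Lambda(G)$, whose elements we call \emph{tame}. We show that $G$ has automatic continuity if $\Lambda(G)=G$ (Theorem~\ref{criterion}). The commutator theorems of Section~3 then reduce Theorems~\ref{main} and~\ref{main2} to the tameness of one involution in a product of alternating groups. This is done in Section~6.

Second, in Section~5 we apply the same idea to a small ball of a length function in place of a normal subgroup. The conclusion is that elements with sufficiently small support are short, up to finitely many coordinates. In Section~7 we cut the involution in half repeatedly. The pieces removed have summable lengths, and what remains has small support.

Some other ingredients have known sources. The diagonal argument in Lemma~\ref{full} goes back to Dixon, Neumann and Thomas \cite{DNT}; see also \cite{SST,RS}. Treating small supports first is the strategy used for measure-preserving transformations in \cite{KT,BBM}. The halving step was suggested by Popov's theorem on quotients of non-separable spaces $L_p$ with $p<1$ \cite{Po}.

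\medskip
\noindent\textbf{Conventions.}
We work in ZFC. We put $\N=\{1,2,\ldots\}$ and $[a,g]=aga^{-1}g^{-1}$. Products of finite groups are unrestricted and carry the product topology. If $G=\prod G_n$, then $G_{\geq N}$ is the open subgroup $\prod_{n\geq N}G_n$, and $g_{\geq N}$ is the projection of $g\in G$ to $G_{\geq N}$. An element is \emph{finitary} if almost all of its coordinates are trivial.

\section{Length functions and alternating groups}

\subsection{Separable length functions}

A \emph{length function} on a group $G$ is a map $\ell:G\to[0,\infty)$ such that
\[
\ell(1)=0,\qquad \ell(g^{-1})=\ell(g),\qquad \ell(gh)\leq\ell(g)+\ell(h).
\]
We call $\ell$ \emph{separable} if, for every $\eps>0$, countably many left translates of the ball $B_\eps=\{g\mid \ell(g)<\eps\}$ cover $G$. No continuity is assumed.

\begin{lemma}\label{pigeon}
Let $\ell$ be a separable length function on $G$. The following hold:
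\begin{enumerate}
\item[(a)] For any homomorphism $\phi:P\to G$, the length function $\ell\circ\phi$ is separable. In particular, so is the restriction of $\ell$ to any subgroup.
\item[(b)] If $(g_\alpha)$ is a family in $G$ with an uncountable index set and $\eps>0$, then there is an uncountable set $\mathcal A$ of indices such that $\ell(g_\alpha^{-1}g_\beta)<\eps$ for all $\alpha,\beta\in\mathcal A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $G=\bigcup_k y_kB_{\eps/2}$. If $g,h$ lie in the same translate, then $\ell(g^{-1}h)<\eps$. This gives (b). For (a), choose a point $x_k$ in each non-empty set $\phi^{-1}(y_kB_{\eps/2})$. The sets $x_k\phi^{-1}(B_\eps)$ cover $P$.
\end{proof}

\begin{lemma}\label{BK}
Let $\pi:G\to H$ be a homomorphism to a separable topological group, and let $V$ be a neighborhood of $1$ in $H$. There is a separable length function $\ell$ on $G$ such that $\pi(B_1)\subseteq V$.
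\end{lemma}

\begin{proof}
By the Birkhoff--Kakutani construction \cite[Section~3.3]{AT}, there is a continuous length function $\lambda$ on $H$ with $\{\lambda<1\}\subseteq V$. The translates of any ball of $\lambda$ by a countable dense set cover $H$, so $\lambda$ is separable. Put $\ell=\lambda\circ\pi$ and apply Lemma~\ref{pigeon}(a).
\end{proof}

\subsection{Products of alternating groups}\label{setup}

Let $Y_1,Y_2,\ldots$ be disjoint non-empty finite sets with $|Y_n|\to\infty$, and let $Y$ be their union. For $A\subseteq Y$ we write $A_n=A\cap Y_n$ and $A_{\geq N}=\bigcup_{n\geq N}A_n$. Lower indices on subsets of $Y$ will always have this meaning, and sequences of subsets will carry upper indices. Put
\[
G(A)=\prod_n\Alt\bigl(A_n\times\{1,2,3,4\}\bigr).
\]
We regard $G(A)$ as the subgroup of $G(Y)$ which fixes all points outside $A\times\{1,2,3,4\}$.

Let $t_A\in G(A)$ be the element which acts on $\{y\}\times\{1,2,3,4\}$ as $(12)(34)$ for every $y\in A$. Then $t_A^2=1$ and $t_At_B=t_{A\triangle B}$. A permutation $\sigma$ of $Y$ which preserves each $Y_n$ induces an element $\sigma\times\mathrm{id}$ of $G(Y)$; its coordinates are even because four copies of $\sigma$ are used. This element conjugates $G(A)$ onto $G(\sigma A)$.

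Let $I(A)=\{n\mid A_n\neq\emptyset\}$. We say that $A$ is \emph{wide} if $I(A)$ is infinite and $|A_n|\to\infty$ as $n\to\infty$ in $I(A)$.

\begin{lemma}\label{half}
Let $\ell$ be a separable length function on $G(Y)$, let $A\subseteq Y$ be wide, and let $\eps>0$. There is a subset $C\subseteq A$ such that $\ell(t_C)<\eps$ and $|C_n|/|A_n|\to1/2$ as $n\to\infty$ in $I(A)$.
\end{lemma}

\begin{proof}
For $n\in I(A)$ let $k_n=\lfloor\frac12\log_2|A_n|\rfloor$. Divide $A_n$ into $2^{k_n}$ parts whose sizes differ by at most $1$, and label the parts by the vectors $x\in\F_2^{k_n}$. For $\alpha\in\F_2^{\N}$, define $A^\alpha\subseteq A$ by letting $A^\alpha_n$ be the union of those parts for which $\sum_{i\leq k_n}\alpha_ix_i=1$.

By Lemma~\ref{pigeon}(b), there are $\alpha\neq\beta$ such that $C=A^\alpha\triangle A^\beta$ satisfies $\ell(t_C)<\eps$. For large $n\in I(A)$, the sequences $\alpha$ and $\beta$ differ in one of the first $k_n$ places. Then $C_n$ consists of exactly half of the parts. Hence $|C_n|$ differs from $|A_n|/2$ by at most $2^{k_n}\leq|A_n|^{1/2}$.
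\end{proof}

\section{Commutator theorems for finite groups}

The commutator formula used in \cite{CER} is a statement about pro-$p$ groups. We replace it by two theorems about finite groups. The first is due to Liebeck and Shalev \cite[Theorem~1.1]{LS}.

\begin{theorem}\label{LS}
There is an absolute constant $c$ with the following property. If $S$ is a finite non-abelian simple group and $\mathcal C\neq\{1\}$ is a conjugacy class of $S$, then $\mathcal C^m=S$ for every integer $m\geq c\log|S|/\log|\mathcal C|$.
\end{theorem}

The second is due to Nikolov and Segal \cite{NS}, and is needed only for Theorem~\ref{main2}. We write $[a,F]$ for the set $\{[a,g]\mid g\in F\}$.

\begin{theorem}\label{NS}
For every $r$ there is an integer $f$ with the following property. If $a_1,\ldots,a_r$ is a symmetric generating set of a finite group $F$, then every element of $[F,F]$ is a product of $f$ elements of the set $[a_1,F]\cdots[a_r,F]$.
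\end{theorem}

\begin{corollary}\label{comm}
The following hold:
\begin{enumerate}
\item[(a)] For every $\delta>0$ there is an integer $K$ with the following property. If $S$ is a finite non-abelian simple group and the conjugacy class of $a\in S$ has at least $|S|^\delta$ elements, then every element of $S$ has the form $[a,g_1]\cdots[a,g_K]$ with $g_i\in S$.
\item[(b)] There is $r_0\geq5$ such that, for $r\geq r_0$, every involution in $\Alt(r)$ which moves at least $r/3$ points has at least $|\Alt(r)|^{1/7}$ conjugates.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) We have $[a,S]=a\mathcal C$, where $\mathcal C$ is the class of $a^{-1}$. Since $\mathcal C$ is invariant under conjugation, $(a\mathcal C)^K=a^K\mathcal C^K$. This equals $S$ once $K\geq c/\delta$.

(b) Such an involution is a product of $k\geq r/6$ disjoint transpositions. It commutes with an odd permutation, so its classes in $\Alt(r)$ and $\Sym(r)$ coincide. Counting only the involutions with the same support gives $(2k-1)(2k-3)\cdots1\geq k!$ conjugates. By Stirling's formula, $k!\geq(r!)^{1/7}$ for large $r$.
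\end{proof}

\section{Automatic continuity via a dense normal subgroup}

In this section $G=\prod G_n$ is a product of arbitrary finite groups.

\begin{definition}
An element $g\in G$ is \emph{tame} if $\ell(g_{\geq N})\to0$ as $N\to\infty$ for every separable length function $\ell$ on $G$. The set of tame elements is denoted by $\Lambda(G)$.
\end{definition}

\begin{theorem}\label{criterion}
If $\Lambda(G)=G$, then $G$ has the automatic continuity property.
\end{theorem}

Before proving this, we record the properties of $\Lambda(G)$ which allow us to apply the results of Section~3.

\begin{lemma}\label{normal}
The following hold:
\begin{enumerate}
\item[(a)] If $\phi:\prod G'_n\to G$ is a product of homomorphisms $G'_n\to G_n$, then $\phi$ takes tame elements to tame elements.
\item[(b)] $\Lambda(G)$ is a normal subgroup of $G$ which contains all finitary elements.
\end{enumerate}
\end{lemma}

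\begin{proof}
(a) We have $\ell(\phi(g)_{\geq N})=(\ell\circ\phi)(g_{\geq N})$, and $\ell\circ\phi$ is separable by Lemma~\ref{pigeon}(a).

(b) The maps $g\mapsto g_{\geq N}$ are homomorphisms, so $\Lambda(G)$ is a subgroup. It clearly contains the finitary elements. It is normal by (a), applied to inner automorphisms of $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
Let $\ell$ be a separable length function on $G$. By Lemma~\ref{BK}, it suffices to find $N$ such that $\ell\leq1/2$ on $G_{\geq N}$.

We first show that, for some $N$, this inequality holds for all finitary elements of $G_{\geq N}$. If not, there are integers $N_1<N_2<\cdots$ and elements $f_i\in\prod_{N_i\leq n<N_{i+1}}G_n$ with $\ell(f_i)>1/2$. Let $g=\prod_if_i\in G$. Then $f_i=g_{\geq N_i}(g_{\geq N_{i+1}})^{-1}$. Since $g$ is tame, $\ell(f_i)\to0$, a contradiction.

Fix such an $N$, and let $g\in G_{\geq N}$ be arbitrary. For $M\geq N$, the element $g(g_{\geq M})^{-1}$ is finitary and lies in $G_{\geq N}$. Thus $\ell(g)\leq1/2+\ell(g_{\geq M})$, and the last term tends to $0$ as $M\to\infty$.
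\end{proof}

\section{Subgroups with small support}

We return to the notation of Subsection~\ref{setup}. Throughout this section $\ell$ is a fixed separable length function on $G(Y)$. For $A\subseteq Y$ put
\[
\rho(A)=\inf_N\ \sup\{\ell(g)\mid g\in G(A_{\geq N})\}\in[0,\infty].
\]
Changing $A$ by a finite set does not affect $\rho(A)$. The main result of this section is the following.

\begin{theorem}\label{nested}
Let $T^0\supseteq T^1\supseteq\cdots$ be subsets of $Y$ such that $\lim_n|T^j_n|/|Y_n|=2^{-j}$ for every $j$. Then $\inf_j\rho(T^j)=0$.
\end{theorem}

We will deduce it from the corresponding statement for disjoint sets, which is proved at the end of the section.

\begin{lemma}\label{full}
Let $A^1,A^2,\ldots$ be pairwise disjoint wide subsets of $Y$. Then $\inf_k\rho(A^k)=0$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{nested}]
Fix $\eps>0$. We will use short elements of $G(Y)$ to move infinitely many of the sets $T^j$ to pairwise disjoint positions.

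\emph{Step 1: making room.}
Choose $N_1<N_2<\cdots$ such that $|T^{3i}_n|\leq2\cdot8^{-i}|Y_n|$ for $n\geq N_i$. For $i\geq1$ put
\[
D^i=T^{3i}_{\geq N_i},\qquad R^i=D^i\setminus D^{i+1}.
\]
The sets $D^i$ are wide, and $\rho(D^i)=\rho(T^{3i})$. They decrease and have empty intersection, so $D^i$ is the disjoint union of the sets $R^m$ with $m\geq i$. For \emph{every} $n$ we have $|D^i_n|\leq2\cdot8^{-i}|Y_n|$, and hence
\[
\sum_{i\geq1}2^i|R^i_n|\leq\tfrac23|Y_n|<\tfrac34|Y_n|\leq|Y_n\setminus D^1_n|.
\]
We can therefore choose pairwise disjoint sets $Q^s\subseteq Y\setminus D^1$, indexed by the non-empty finite binary words $s$, such that $|Q^s_n|=|R^i_n|$ for all $n$, where $i$ is the length of $s$. For each such $s$, fix a bijection $R^i\to Q^s$ which maps $R^i_n$ onto $Q^s_n$ for all $n$.

\emph{Step 2: an uncountable family of involutions.}
For $\alpha\in\{0,1\}^{\N}$ let $\alpha|i$ be the prefix of $\alpha$ of length $i$. Let $\sigma_\alpha$ be the involution of $Y$ which, for every $i$, interchanges $R^i$ and $Q^{\alpha|i}$ by the chosen bijection, and which fixes all other points. Let $h_\alpha=\sigma_\alpha\times\mathrm{id}\in G(Y)$. Note that
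\[
\sigma_\beta(D^i)=\bigcup_{m\geq i}Q^{\beta|m}.
\]
If $\alpha|i\neq\beta|i$, then none of the words $\beta|m$ with $m\geq i$ is a prefix of $\alpha$. In that case $\sigma_\alpha$ fixes $\sigma_\beta(D^i)$ pointwise, so
\begin{equation}\label{move}
\sigma_\alpha\sigma_\beta(D^i)=\sigma_\beta(D^i).
\end{equation}

\emph{Step 3: conclusion.}
By Lemma~\ref{pigeon}(b), there is an uncountable set $\mathcal A\subseteq\{0,1\}^{\N}$ such that $\ell(h_\alpha h_\beta)<\eps$ for all $\alpha,\beta\in\mathcal A$. Being uncountable, $\mathcal A$ has a non-isolated point $\alpha$. Choose $\beta_1,\beta_2,\ldots\in\mathcal A\setminus\{\alpha\}$ so that the first place $i_k$ at which $\beta_k$ differs from $\alpha$ increases strictly with $k$. Put $A^k=\sigma_{\beta_k}(D^{i_k})$.

Each $A^k$ is wide. It is a union of sets $Q^s$ for words $s$ which first differ from $\alpha$ at the place $i_k$, so the $A^k$ are pairwise disjoint. By Lemma~\ref{full}, we have $\rho(A^k)<\eps$ for some $k$. By \eqref{move}, the element $h_\alpha h_{\beta_k}$ conjugates $G(D^{i_k}_{\geq N})$ onto $G(A^k_{\geq N})$ for every $N$. Its length is less than $\eps$, so
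\[
\rho(T^{3i_k})=\rho(D^{i_k})\leq\rho(A^k)+2\eps<3\eps.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{full}]
Let $r_0$ be as in Corollary~\ref{comm}(b), and let $K$ be the constant of Corollary~\ref{comm}(a) for $\delta=1/7$. Fix $\eps>0$. We show that $\rho(A^k)\leq4K\eps$ for some $k$.

The sets $A^k$ are disjoint, and only finitely many of them meet any given $Y_n$. Hence the full direct product $P=\prod_kG(A^k)$ is a subgroup of $G(Y)$. Let $\pr_k:P\to G(A^k)$ be the projections, and let $W=B_\eps\cap P$. By Lemma~\ref{pigeon}(a), there are $x_1,x_2,\ldots\in P$ with $P=\bigcup_kx_kW$.

We claim that $\pr_k(W)=G(A^k)$ for some $k$. Otherwise, for every $k$ we can pick $z_k\in G(A^k)\setminus\pr_k(x_kW)$. The element $(z_k)_k$ of $P$ then lies in none of the sets $x_kW$, which is impossible. Fix $k$ as in the claim, and write $A=A^k$.

By Lemma~\ref{half}, there is $C\subseteq A$ such that $a=t_C$ satisfies $\ell(a)<\eps$ and $|C_n|/|A_n|\to1/2$ along $I(A)$. Choose $N$ so that $4|A_n|\geq r_0$ and $|C_n|\geq|A_n|/3$ for all $n\geq N$ in $I(A)$. Now apply Corollary~\ref{comm} in each of these coordinates. It shows that every $g\in G(A_{\geq N})$ can be written as
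\[
g=[a,g_1]\cdots[a,g_K]\qquad\text{with } g_1,\ldots,g_K\in G(A_{\geq N}).
\]
Choose $w_i\in W$ with $\pr_k(w_i)=g_i$. The other components of $w_i$ centralize $G(A)$, and $a\in G(A)$, so $[a,g_i]=[a,w_i]$. Each of these commutators has length less than $4\eps$. Therefore $\ell(g)<4K\eps$, as required.
\end{proof}

\section{Tameness: reduction to the alternating case}

In Section~7 we prove the following result, in the notation of Subsection~\ref{setup}.

\begin{theorem}\label{ttame}
The involution $t_Y$ is a tame element of $G(Y)$.
\end{theorem}

Here we explain how it implies the results stated in the introduction. Let $\tau_m=(1\,2)(3\,4)\cdots(4m-1\ \,4m)\in\Alt(4m)$.

\begin{lemma}\label{embed}
There is $\delta>0$ with the following property. Let $S_n$ be finite simple groups with $\deg(S_n)\to\infty$. Then there are integers $m_n\to\infty$ and homomorphisms $\phi_n:\Alt(4m_n)\to S_n$ such that, for all large $n$, the group $S_n$ is non-abelian and $\phi_n(\tau_{m_n})$ has at least $|S_n|^\delta$ conjugates.
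\end{lemma}

\begin{proof}
The degree is bounded on cyclic groups of prime order, on sporadic groups and on alternating groups of bounded degree. By the adjoint representation, it is also bounded on groups of Lie type of bounded rank. So for large $n$ the group $S=S_n$ is either $\Alt(r)$ or a classical group of untwisted rank $r$, where $r=r_n\to\infty$. For the finitely many other $n$, we take $m_n=1$ and $\phi_n$ trivial.

If $S=\Alt(r)$, take $m=\lfloor r/4\rfloor$ and the standard embedding, and apply Corollary~\ref{comm}(b).

Now let $S$ be classical, of rank $r\geq8$ over $\F_q$. Its natural module has dimension at most $2r+1$ over $\F_q$, or dimension $r+1$ over $\F_{q^2}$, so $|S|\leq q^{9r^2}$. Put $m=\lfloor r/8\rfloor$, so that $m\geq r/16$. The natural module has a totally singular subspace of dimension $4m$, where in the linear case any subspace will do. The corresponding Levi subgroup gives a homomorphism $SL_{4m}(\F_q)\to S$ whose kernel consists of scalar matrices. Let $\phi_n$ be its restriction to the even permutation matrices.

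After reordering the basis, $\tau_m$ is the middle matrix in the following identity, where all blocks have size $2m$:
\[
\begin{pmatrix}1&Z\\0&1\end{pmatrix}
\begin{pmatrix}0&1\\1&0\end{pmatrix}
\begin{pmatrix}1&Z\\0&1\end{pmatrix}^{-1}
=\begin{pmatrix}Z&1-Z^2\\1&-Z\end{pmatrix}.
\]
Different matrices $Z$ over $\F_q$ give non-proportional matrices on the right. Hence $\phi_n(\tau_m)$ has at least $q^{4m^2}\geq q^{r^2/64}\geq|S|^{1/576}$ conjugates. We may take $\delta=1/576$.
\end{proof}

\begin{theorem}\label{alltame}
If $G=\prod S_n$, where the $S_n$ are finite simple groups with $\deg(S_n)\to\infty$, then $\Lambda(G)=G$.
\end{theorem}

\begin{proof}
Take $m_n$ and $\phi_n$ from Lemma~\ref{embed}, and let $|Y_n|=m_n$. Identify $G(Y)$ with $\prod\Alt(4m_n)$ so that $t_Y=(\tau_{m_n})_n$. By Theorem~\ref{ttame} and Lemma~\ref{normal}(a), the element $a=(\phi_n(\tau_{m_n}))_n$ lies in $\Lambda(G)$.

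By Corollary~\ref{comm}(a), there are $K$ and $N$ such that every element of $G_{\geq N}$ has the form $[a,g_1]\cdots[a,g_K]$ with $g_i\in G_{\geq N}$. Since $\Lambda(G)$ is normal, it contains $G_{\geq N}$. It also contains the finitary elements, so it equals $G$.
\end{proof}

Theorems~\ref{alltame} and~\ref{criterion} give the implication (b)$\Rightarrow$(a) of Theorem~\ref{main}. The reverse implication is proved in Appendix~A.

\begin{proof}[Proof of Theorem~\ref{main2}]
Let $G=\prod G_n$. By Theorem~\ref{alltame} and Lemma~\ref{normal}(a), the subgroup $\prod_nS_{n,i}$ lies in $\Lambda(G)$ for every $i$. Every finite simple group is generated by two elements \cite{AG}. We can therefore find $a_1,\ldots,a_{4d}\in\Lambda(G)$ whose $n$-th coordinates form a symmetric generating set of $G_n$ for every $n$.

Choose $N$ so that all $S_{n,i}$ with $n\geq N$ are non-abelian. Then $G_n$ is perfect for $n\geq N$. Applying Theorem~\ref{NS} in each coordinate, we see that every element of $G_{\geq N}$ is a finite product of commutators $[a_j,g]$ with $g\in G_{\geq N}$. As before, it follows that $\Lambda(G)=G$, and Theorem~\ref{criterion} applies.
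\end{proof}

\begin{proof}[Proof of Corollary~\ref{examples}]
Part (a) is a special case of Theorem~\ref{main}. Part (c) follows as well, because $\bigoplus S_n$ is dense in $\prod S_n$.

For (b) we use a construction of the type given in \cite[Proposition~3.2]{Wi}. Partition a countable set $X$ into subsets $X_n$ of size $n$, for $n\geq5$. Let $U=\prod\Alt(X_n)$, let $F$ be the group of finitely supported even permutations of $X$, and let $L=FU\leq\Sym(X)$. Every element of $F$ centralizes an open subgroup of $U$. Hence $L$ has a group topology in which $U$ is a compact open subgroup, and the index of $U$ is countable.

The normal subgroup $F$ is simple and has trivial centralizer, so it lies in every non-trivial normal subgroup of $L$. It is also dense, so $L$ is topologically simple. Finally, a homomorphism from $L$ to a separable group is continuous on the open subgroup $U$ by (a), and is therefore continuous.
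\end{proof}

\section{Tameness: the alternating case}

In this section we prove Theorem~\ref{ttame}. Fix a separable length function $\ell$ on $G(Y)$ and a number $\eps>0$, and define $\rho$ as in Section~5. Since $\rho$ ignores finite sets, these have to be treated separately.

\begin{claim}\label{finite}
There is $N_0$ such that $\ell(t_E)\leq\eps$ for every finite set $E\subseteq Y_{\geq N_0}$.
\end{claim}

\begin{proof}
Suppose not. Then there are integers $N_1<N_2<\cdots$ and sets
\[
E^i\subseteq Z^i:=\bigcup_{N_i\leq n<N_{i+1}}Y_n
\]
such that $\ell(t_{E^i})>\eps$ for all $i$. Partition $\N$ into infinitely many infinite sets $J_1,J_2,\ldots$, and put $A^k=\bigcup_{i\in J_k}Z^i$. The sets $A^k$ are wide and pairwise disjoint. For each $k$ and each $N$, the group $G(A^k_{\geq N})$ contains $t_{E^i}$ for all large $i\in J_k$. Thus $\rho(A^k)\geq\eps$ for every $k$, contrary to Lemma~\ref{full}.
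\end{proof}

Now fix any $N\geq N_0$ and put $T^0=Y_{\geq N}$, so that $(t_Y)_{\geq N}=t_{T^0}$. We construct sets $T^0\supseteq T^1\supseteq\cdots$ with $\lim_n|T^j_n|/|Y_n|=2^{-j}$ by induction.

Suppose that $T^{j-1}$ has been defined. It is wide and meets almost all $Y_n$. By Lemma~\ref{half}, there is $C^j\subseteq T^{j-1}$ such that
\[
\ell(t_{C^j})<2^{-j}\eps\qquad\text{and}\qquad \lim_n|C^j_n|/|T^{j-1}_n|=1/2.
\]
The set $T^j=T^{j-1}\setminus C^j$ then has the required density.

By Theorem~\ref{nested}, we have $\rho(T^j)<\eps$ for some $j$. Hence there is $M$ such that the set $T'=T^j_{\geq M}$ satisfies $\ell(t_{T'})<\eps$. The set $E=T^j\setminus T'$ is a finite subset of $Y_{\geq N_0}$, and $T^0$ is the disjoint union of $C^1,\ldots,C^j$, $E$ and $T'$. Using Claim~\ref{finite}, we obtain
\[
\ell\bigl((t_Y)_{\geq N}\bigr)\leq\sum_{i=1}^j\ell(t_{C^i})+\ell(t_E)+\ell(t_{T'})<3\eps.
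\]
This holds for all $N\geq N_0$. Since $\eps$ and $\ell$ were arbitrary, $t_Y$ is tame. \qed

\appendix
\section*{Appendix A: On products of groups of bounded degree}

For completeness we prove the implication (a)$\Rightarrow$(b) of Theorem~\ref{main}. The ultraproduct argument is standard; compare \cite{Th,TZ}.

Suppose that (b) fails. Then there are an integer $d$, an infinite set $I\subseteq\N$ and finite fields $K_n$ such that $S_n\leq GL_d(K_n)$ for $n\in I$. Let $K$ be the ultraproduct of the fields $K_n$ with respect to a non-principal ultrafilter on $I$. We obtain a homomorphism $\pi:G\to GL_d(K)$. It is trivial on finitary elements, and it is non-trivial on any element all of whose coordinates are non-trivial.

If $K$ has characteristic $0$, let $L=\mathbb C$. If $K$ has characteristic $p$, let $L$ be the completion of an algebraic closure of $\F_p((x))$. In both cases $L$ is a separable metrizable topological field. It is algebraically closed, of transcendence degree $2^{\aleph_0}$ over its prime field. Since $|K|\leq2^{\aleph_0}$, the field $K$ embeds in $L$.

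Thus $\pi$ gives a non-trivial homomorphism from $G$ to the separable Hausdorff group $GL_d(L)$. Its kernel is dense, so it is not continuous. \qed

\end{document}
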